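# The modified De Giorgi conjecture in every dimension, and the Canham–Helfrich limit of functionalized Cahn–Hilliard energies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that phase fields with bounded diffuse area and bounded diffuse Willmore energy converge to integral varifolds with square-integrable mean curvature in every dimension. This settles the modified De Giorgi conjecture, previously known in dimensions two and three. We also prove Γ-convergence at $C^2$ interfaces to the Canham–Helfrich energy with arbitrary spontaneous curvature. The spontaneous curvature is the Melnikov integral found by Promislow and Wu. The new tools are an integral form of Modica's inequality and an obstacle problem that isolates outer sheets of an interface of higher multiplicity.

## 1. Introduction

### Setting

Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be open. Let $W\in C^3(\mathbb R)$ be nonnegative, with $W''>0$ on its zero set $\mathcal Z$. We assume one of the following.

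* **(D)** $\mathcal Z=\{0,1\}$, and for some $p\ge2$ we have $C^{-1}(1+|s|)^{p-2}\le W''(s)\le C(1+|s|)^{p-2}$ for $s\notin(0,1)$.
* **(P)** $W$ is $1$-periodic and $\mathcal Z=\mathbb Z$.

After an affine change of the unknown, these include $(1-u^2)^2$ and De Giorgi's potential $1-\cos u$. Let $b\in C^1(\mathbb R)$ satisfy $|b|\le C\sqrt W$, with $b$ also $1$-periodic in case (P). Put
$$\sigma=\int_0^1\sqrt{2W},\qquad a=\frac1\sigma\int_0^1 b .$$
Call $u$ *admissible* if $u\in H^2_{\rm loc}$ and $W'(u)\in L^2_{\rm loc}$. Define
$$e=\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon,\quad \xi=\frac\varepsilon2|\nabla u|^2-\frac{W(u)}\varepsilon,\quad v=-\varepsilon\Delta u+\frac{W'(u)}\varepsilon,\quad R=v-b(u).$$
The weak functionalized Cahn–Hilliard (FCH) energy of Promislow and Wu [PW], for one order parameter and divided by $\varepsilon^3$, is
$$\mathcal F_\varepsilon(u)=\int_\Omega \frac{R^2}{2\varepsilon}-\eta_1\frac\varepsilon2|\nabla u|^2-\eta_2\frac{W(u)}\varepsilon
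=\frac12\int_\Omega \frac{R^2}{\varepsilon}+\gamma e+(\eta_2-\eta_1)\xi, \tag{1}$$
where $\gamma=-(\eta_1+\eta_2)$. We set $\mathcal F_\varepsilon=+\infty$ on inadmissible functions.

Promislow and Wu evaluate their multicomponent energy on one-dimensional profiles placed along a smooth hypersurface. They obtain a Canham–Helfrich energy whose spontaneous curvature is a Melnikov integral, here $a$. The underlying question is whether this is the true limit, with no assumption on the shape of $u$.

### Previous results

For $b=0$ and $\eta_1=\eta_2<0$, this question is De Giorgi's conjecture [DG] as modified by Bellettini and Paolini [BP], who proved the upper bound.

* After partial results in [BM1, Mos], Röger and Schätzle [RS] proved the lower bound and the integrality of the limit for $n=2,3$ and quartic $W$. Nagase and Tonegawa [NT] gave another proof for $n=2$.
* Bellettini, Freguglia and Picenni [BFP] showed that De Giorgi's unmodified functional loses its curvature term in the limit. They record the modified conjecture as open for $n\ge4$.
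* In general dimension, integrality is known for critical points [HT] and under stronger curvature hypotheses. Nguyen and Wang [NW] assume bounds on $\|u\|_\infty$ and on $\int|v/(\varepsilon|\nabla u|)|^q\,\varepsilon|\nabla u|^2$ for some $q>n-1$.
* Spontaneous curvature terms of the form $b(u)$ go back to [DLRW]. The Helfrich approximation theorem of [BM2] concerns zero spontaneous curvature and an energy that controls the full second fundamental form. I know of no Γ-convergence theorem for (1) with general $a$, even for $n=2,3$.

### New results

Write $\mathcal H=\mathcal H^{n-1}$. Limits are taken along sequences $\varepsilon\to0$, and $\rightharpoonup$ denotes local weak convergence of measures. We usually omit the index $\varepsilon$.

**Theorem 1.** *Let $u_\varepsilon$ be admissible, with $e\,dx\rightharpoonup\mu$ and $\varepsilon^{-1}v^2dx\rightharpoonup\alpha$ for Radon measures $\mu,\alpha$ on $\Omega$. Then $\xi\to0$ in $L^1_{\rm loc}$, and $\mu/\sigma$ is the weight of an integral $(n-1)$-varifold. This varifold has generalized mean curvature $H$, and*
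$$v\nabla u\,dx\rightharpoonup H\mu,\qquad |H|^2\mu\le\alpha .$$

For a set $E$ of locally finite perimeter, let $\nu_E$ be the inner normal on the reduced boundary $\partial^*E$. Put $\mu_E=\sigma\mathcal H\llcorner\partial^*E$.

**Theorem 2.** *Suppose in addition that $u_\varepsilon\to\chi_E$ in $L^1_{\rm loc}$ and $\varepsilon^{-1}R^2dx\rightharpoonup\beta$. Then $\mu\ge\mu_E$ and, with $h=H\cdot\nu_E$,*
$$\beta\ \ge\ (h-a)^2\mu_E+|H|^2(\mu-\mu_E). \tag{2}$$

This goes beyond what Theorem 1 and Cauchy–Schwarz give. At a point of $\partial^*E$ with multiplicity $\theta$, they give only the density $\sigma(\theta h-a)^2/\theta$, which vanishes when $\theta=3$ and $h=a/3$.

On a $C^2$ boundary, $h$ is the sum of the principal curvatures, positive for balls.

**Theorem 3.**

*(a) Let $\eta_1,\eta_2<0$, and let $E$ have $C^2$ boundary in $\Omega$. If $u_\varepsilon\to\chi_E$ in $L^1_{\rm loc}$, then*
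$$\liminf\mathcal F_\varepsilon(u_\varepsilon)\ge\frac\sigma2\int_{\partial E\cap\Omega}\big[(h-a)^2+\gamma\big]\,d\mathcal H .$$
*If $E\subset\mathbb R^n$ is a bounded $C^2$ open set with $\mathcal H(\partial E\cap\partial\Omega)=0$, the right side is the $\Gamma(L^1)$-limit of $\mathcal F_\varepsilon$ at $\chi_E$. In particular, the modified De Giorgi conjecture holds in every dimension.*

*(b) Let $\Omega$ be a flat torus and let $\eta_1,\eta_2\in\mathbb R$ be arbitrary. If $u_\varepsilon\to\chi_E$ in $L^1$, $e\,dx\rightharpoonup\mu$ and $\sup\mathcal F_\varepsilon(u_\varepsilon)<\infty$, then*
$$\liminf\mathcal F_\varepsilon(u_\varepsilon)\ge\frac12\int\big[(h-a)^2+\gamma\big]d\mu_E+\frac12\int\big[|H|^2+\gamma\big]d(\mu-\mu_E).$$
*Some sequence attains this bound in each of the following cases:*

* *$E$ has $C^2$ boundary and $\mu=\mu_E$;*
* *$a>0$, $E=\emptyset$ and $\mu=2\sigma\mathcal H\llcorner\Gamma$, where $\Gamma$ is a closed embedded $C^2$ hypersurface.*

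### Consequences for bilayers, and scope

The last case of Theorem 3 is the symmetric FCH bilayer. Its profile is homoclinic for the potential $W-\varepsilon\int_0^u b$, whose well depths differ by $O(\varepsilon)$.

Case (P) gives asymmetric multicomponent bilayers. The energy of [PW] has a mixing potential $\mathbf W$ and a non-gradient field $\mathbf V$ on $\mathbb R^N$. Constrain the composition to a smooth closed curve $c$ through the solvent state $c(0)=0$, with $\mathbf W>0$ on the rest of the curve. Parametrize $c$ by arclength, normalize its length to one, and write $\mathbf u=c(u)$. The constrained residual is the tangential part of $\varepsilon^2\Delta\mathbf u-\nabla\mathbf W+\varepsilon\mathbf V$. The resulting energy is (1), with $W=\mathbf W\circ c$ and $b=\mathbf V(c)\cdot c'$. Thus
$$a=\sigma^{-1}\oint_c\mathbf V\cdot d\mathbf u,$$
which is the Melnikov parameter $a_0$ of [PW] for this homoclinic loop. Theorem 3 shows that their Canham–Helfrich formula is the variational limit of the constrained model.

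I do not treat unconstrained vector potentials, or wells whose depths differ by $O(1)$. In the latter regime the lower bound can fail, as shown for a related FCH energy in [DP].

### Tools and conventions

We use two theorems on varifolds with locally bounded first variation.

* **Rectifiability** (Allard [A1]; see [Si, Theorem 42.4]). If the weight has positive $(n-1)$-density almost everywhere, the varifold is rectifiable.
* **Locality** (Menne [Me, Theorem 1], extending Schätzle [Sc]). An integral varifold is covered, up to a null set, by countably many $C^2$ hypersurfaces. On each of them its mean curvature agrees almost everywhere with the classical one. Consequently $H$ is normal, and two such varifolds have the same $H$ at $\mathcal H$-almost every point where both have positive density.

We also use the following standard fact about measures.

**(CS)** If $|f_j|^2\le g_jk_j$ with $g_j,k_j\ge0$, and these densities converge weakly to measures $f,g,k$, then $f\ll k$ and $|df/dk|^2k\le g$.

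For fixed $\varepsilon$, mollifications of an admissible function converge in $H^2_{\rm loc}$, and also in $L^{2p-2}_{\rm loc}$ in case (D). All the densities above then converge in $L^1_{\rm loc}$. Theorems 1 and 2 are local, so we may assume that each $u_\varepsilon$ is smooth. We pass to subsequences freely. In Sections 2–4 the hypotheses of Theorem 1 are in force, and constants may depend on the local bounds for $\int(e+v^2/\varepsilon)$.

## 2. Two estimates

Modica [Mo] proved by the maximum principle that $\xi\le0$ for bounded entire solutions of $v=0$. The following integral substitute is the key to Theorem 1. Its constants do not depend on $n$, $W$ or $\varepsilon$.

**Lemma 4.** *For smooth $u$ and $\zeta\in C^1_c(\Omega)$,*
$$\int_{\{\xi>0\}}\zeta^2\frac{|\nabla\xi|^2}{\varepsilon|\nabla u|^2}\le3\int\zeta^2\frac{v^2}\varepsilon+16\int|\nabla\zeta|^2\xi_+ .$$

*Proof.* Fix $\tau>0$ and put
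$$F=\varepsilon^{-2}W+\tau,\qquad P=\tfrac12|\nabla u|^2-F(u),\qquad f=-\Delta u+F'(u).$$
The vector field
$$Y=D^2u\,\nabla u-\Delta u\,\nabla u=\nabla P+f\nabla u$$
satisfies $\operatorname{div}Y=|D^2u|^2-(\Delta u)^2$. The function $\psi=P_+/\max(|\nabla u|^2,2\tau)$ is locally Lipschitz, and $0\le\psi\le\frac12$.

On $\{P>0\}$ we have $\psi=P/|\nabla u|^2$. There, set $\nu=\nabla u/|\nabla u|$ and $X=\nabla P/|\nabla u|$. Then
$$D^2u\,\nu=X+F'\nu,\qquad Y=|\nabla u|(X+f\nu),\qquad |\nabla u|\nabla\psi=(1-2\psi)X-2\psi F'\nu .$$
Using $|D^2u|\ge|D^2u\,\nu|$ and $\Delta u=F'-f$, we get
$$\operatorname{div}Y\ge|X|^2-f^2+2F'(X\cdot\nu+f),$$
$$Y\cdot\nabla\psi=(1-2\psi)(|X|^2+fX\cdot\nu)-2\psi F'(X\cdot\nu+f).$$
The terms containing $F'$ cancel in $\operatorname{div}(\psi Y)$. Since $2(|X|^2+fX\cdot\nu)=|X|^2-f^2+|X+f\nu|^2$, we obtain
$$\operatorname{div}(2\psi Y)\ge|X|^2-f^2+(1-2\psi)|X+f\nu|^2\ge|X|^2-f^2 . \tag{3}$$

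On $\{P\le0\}$ the left side of (3) vanishes almost everywhere. On $\{P>0\}$ we have $|2\psi Y|\le\sqrt{2P}\,(|X|+|f|)$. Multiply by $\zeta^2$, integrate by parts and use Young's inequality:
$$\int_{\{P>0\}}\zeta^2(|X|^2-f^2)\le\frac12\int_{\{P>0\}}\zeta^2(|X|^2+f^2)+8\int|\nabla\zeta|^2P_+ .$$
Now $P=\xi/\varepsilon-\tau$ and $f=v/\varepsilon$. Rearrange, multiply by $2\varepsilon$, and let $\tau\downarrow0$. ∎

The next estimate is a version of the usual bound on the energy near the wells; compare [HT, RS]. Let $I=[0,1]$ in case (D) and $I=\mathbb R$ in case (P). For small $\delta>0$ put
$$K_\delta=\{s\in I:W(s)>\delta^2\}.$$
This set has one component between each pair of consecutive zeros of $W$.

**Lemma 5.** *For $O\Subset\Omega$ and small $\delta$,*
$$\int_{O\cap\{u\notin K_\delta\}}e\le C(\delta+\varepsilon^2),\qquad \int_O\varepsilon^3|D^2u|^2+\varepsilon|\nabla e|\le C. \tag{4}$$

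*Proof.* Define $g=W'$ outside $K_\delta$, and $g=\delta W'/\sqrt W$ on $K_\delta$. Then $g$ is locally Lipschitz and $g^2\le gW'$. Outside $K_\delta$ we have $g'\ge c>0$ and $W\le CW'^2$. On $K_\delta$ we have $|g'|=2\delta|(\sqrt W)''|\le C\delta$, because $W\in C^3$ has nondegenerate zeros.

For a cutoff function $\zeta$,
$$\int\zeta^2\Big(\varepsilon g'(u)|\nabla u|^2+\frac{gW'}\varepsilon\Big)=\int\zeta^2vg-2\varepsilon\zeta g\nabla u\cdot\nabla\zeta\le\int\zeta^2\frac{g^2}{2\varepsilon}+C\varepsilon^2 .$$
Absorbing the term $g^2$ gives
$$\int_{\{u\notin K_\delta\}}\zeta^2\big(e+W'^2/\varepsilon\big)\le C(\delta+\varepsilon^2).$$
This proves the first bound.

Since $W'^2\le CW$ on $I$, it also shows that $W'^2/\varepsilon$ is bounded in $L^1_{\rm loc}$. Hence so is $\varepsilon^3(\Delta u)^2$. By the interior estimate $\int\zeta^2|D^2u|^2\le C\int\zeta^2(\Delta u)^2+C\int|\nabla\zeta|^2|\nabla u|^2$, so is $\varepsilon^3|D^2u|^2$. Finally, $\varepsilon|\nabla e|\le\varepsilon^3|D^2u|^2+\varepsilon|\nabla u|^2+W'^2/\varepsilon$. ∎

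**Corollary 6.** *The functions $\xi_+$ are bounded in $W^{1,1}_{\rm loc}$ and tend to zero in $L^1_{\rm loc}$.*

*Proof.* The bound follows from Lemma 4 and Cauchy–Schwarz. Hence $\xi_+$ is bounded in $L^{n/(n-1)}_{\rm loc}$. The set $O\cap\{u\in K_\delta\}$ has volume at most $C\varepsilon/\delta^2$. By Hölder's inequality and (4),
$$\int_O\xi_+\le C(\varepsilon/\delta^2)^{1/n}+C(\delta+\varepsilon^2).$$
Let $\varepsilon\to0$ and then $\delta\to0$. ∎

## 3. Equipartition and rectifiability

We follow the route from monotonicity to rectifiability used in [I, HT, RS]. The usual obstruction is the error term involving $\xi_+$ in the monotonicity formula. Corollary 6 lets us absorb this term into the stress tensor.

Direct differentiation gives
$$\operatorname{div}\big(e\,\mathrm{Id}-\varepsilon\nabla u\otimes\nabla u\big)=v\nabla u. \tag{5}$$
Define
$$m=e+\xi_+=\varepsilon|\nabla u|^2+\xi_-,\qquad S=m\,\mathrm{Id}-\varepsilon\nabla u\otimes\nabla u,\qquad J=v\nabla u+\nabla\xi_+ .$$
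Then
$$\operatorname{div}S=J,\qquad \operatorname{tr}S=(n-1)m+\xi_-,\qquad S\le m\,\mathrm{Id}.$$
By Corollary 6, $m\,dx\rightharpoonup\mu$ and $J$ is bounded in $L^1_{\rm loc}$.

We identify densities with measures. The divergence theorem for $S(y)(y-x)$ on $B_r=B_r(x)$ gives
$$\frac d{dr}\frac{m(B_r)}{r^{n-1}}\ge\frac{\xi_-(B_r)}{r^n}-\frac{|J|(B_r)}{r^{n-1}} . \tag{6}$$

**Step 1: $\mu$ has positive lower $(n-1)$-density $\mu$-almost everywhere.**

Fix an open set $O\Subset\Omega$ and $0<r_0<\operatorname{dist}(O,\partial\Omega)$. Given $\Lambda,\kappa>0$, let $G_\varepsilon$ be the set of $x\in O$ such that
$$|J|(B_r(x))\le\Lambda\, m(B_r(x))\ \text{ for all }r\le r_0,\qquad\text{and}\qquad m(B_\varepsilon(x))\ge\kappa\varepsilon^{n-1}.$$
By the Besicovitch covering theorem, the first condition fails on a set of $m$-measure at most $C/\Lambda$.

Cover the set where the second condition fails by balls $B$ of radius $\varepsilon$, centred in that set and with bounded overlap. Each satisfies $|B\cap\{u\in K_\delta\}|\le\kappa\varepsilon^n/\delta^2$. The Hölder and Sobolev inequalities give
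$$\int_{B\cap\{u\in K_\delta\}}e\le C(\kappa/\delta^2)^{1/n}\int_B(\varepsilon|\nabla e|+e).$$
Sum over the balls, and use (4) and $m\le2e$:
$$\limsup_{\varepsilon\to0}m(O\setminus G_\varepsilon)\le C\big(\Lambda^{-1}+\delta+(\kappa/\delta^2)^{1/n}\big). \tag{7}$$

For $x\in G_\varepsilon$, (6) gives $m(B_r(x))\ge\kappa'r^{n-1}$ for $\varepsilon\le r\le r_0$, where $\kappa'=\kappa\exp(-\Lambda r_0)$. So every limit point of the sets $G_\varepsilon$ belongs to the closed set
$$G=\{x\in\overline O:\mu(\overline B_r(x))\ge\kappa'r^{n-1}\text{ for all }r\le r_0\}.$$
Each compact subset of $O\setminus G$ is therefore disjoint from $G_\varepsilon$ for small $\varepsilon$. Hence $\mu(O\setminus G)$ is at most the right side of (7). That can be made arbitrarily small by choosing $\Lambda$ and $\delta$, and then $\kappa$.

**Step 2: $\xi_-\to0$ in $L^1_{\rm loc}$.**

Let $\xi_-dx\rightharpoonup\omega\le\mu$ and $|J|dx\rightharpoonup\lambda$. For $\mu$-almost every $x$ there is $\Lambda$ such that $\lambda(B_r(x))\le\Lambda\mu(B_r(x))$ for all small $r$. Passing to the limit in (6), in the sense of distributions in $r$, gives
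$$\frac d{dr}\Big(\exp(\Lambda r)\frac{\mu(B_r)}{r^{n-1}}\Big)\ge\frac{\omega(B_r)}{r^n}.$$
Thus $r^{-n}\omega(B_r)$ is integrable near $0$. If $d\omega/d\mu(x)>0$, Step 1 bounds this function below by $c/r$, a contradiction. So $\omega=0$.

**Step 3: the limit varifold.**

Let $V_\varepsilon$ be the varifold with weight $\varepsilon|\nabla u|^2dx$ and planes $(\nabla u)^\perp$. Since $\xi\to0$, any limit $V$ has weight $\mu$. By (5),
$$\delta V(X)=-\lim\int v\nabla u\cdot X .$$
By (CS), $\delta V=-H\mu$ with $|H|^2\mu\le\alpha$. Step 1 and Allard's theorem show that $V$ is rectifiable. In particular, $V$ is determined by $\mu$.

This proves all of Theorem 1 except integrality.

## 4. Integrality

Write $x=(y,t)\in\mathbb R^{n-1}\times\mathbb R$, and let $\nabla'$ be the gradient in $y$. Let $D$ be the unit ball of $\mathbb R^{n-1}$, and put $\pi=\mathcal H\llcorner\{t=0\}$. Part (ii) of the next lemma is needed only in Section 5, for periodic potentials.

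**Lemma 7.** *Suppose that, in $B_3$, the integrals $\int v^2/\varepsilon$ are bounded and*
$$e\,dx\rightharpoonup\Theta\pi,\qquad 1_{\{u<k\}}e\,dx\rightharpoonup\Theta_k\pi,$$
*where $k\in\mathcal Z\cup\{+\infty\}$ and $\Theta,\Theta_k$ are constants. Then:*

*(i) $\Theta_k/\sigma$ is an integer.*

*(ii) If $k<\infty$ and $\Theta_k>0$, then for each $\eta\in(0,1)$,*
$$\big|\{y\in D:\min_{|t|\le\eta}u(y,t)>k-1+\eta\}\big|\to0 .$$

*Proof.* By Section 3, $\xi\to0$ and the limit varifold has horizontal tangent planes. Thus
$$|\xi|+\varepsilon|\nabla'u|^2\to0\quad\text{in }L^1_{\rm loc}. \tag{8}$$

We claim that $\operatorname{div}(1_{\{u<k\}}S)=1_{\{u<k\}}J$. For finite $k$, approximate $1_{(-\infty,k)}$ by smooth functions $\vartheta$ with $\vartheta'$ supported in $[k-\tau,k]$ and $|\vartheta'|\le C/\tau$. The extra term in the divergence is $\vartheta'(u)S\nabla u=\vartheta'(u)\xi_-\nabla u$. On its support, $\xi_-\le W(u)/\varepsilon\le C\tau^2/\varepsilon$. So it vanishes as $\tau\to0$, which proves the claim.

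*Most vertical lines carry the same energy.* This part is the argument of Allard's strong constancy lemma [A2]. Take $\chi\in C_c^\infty((-\eta,\eta);[0,1])$ equal to $1$ on $[-\eta/2,\eta/2]$. For $|y|<2$ set
$$F(y)=\int\chi(t)\,1_{\{u<k\}}\,m\,dt .$$
Then $F\rightharpoonup\Theta_k$. The claim gives $\nabla'F=\operatorname{div}'M+z$, where for $i,j<n$
$$M_{ij}=\int\chi\,1_{\{u<k\}}\,\varepsilon\,\partial_iu\,\partial_ju\,dt,\qquad z_i=\int1_{\{u<k\}}\big(\chi J_i-\chi'\varepsilon\,\partial_iu\,\partial_nu\big)dt .$$
Here $M\to0$ in $L^1$ by (8), and $z$ is bounded in $L^1$.

Let $\phi$ be a cutoff function in $\{|y|<2\}$ equal to $1$ on $D$, and put $\tilde F=\phi(F-\Theta_k)$. Then $\nabla'\tilde F=\operatorname{div}'(\phi M)+\tilde z$, where $\tilde z$ is bounded in $L^1$ and supported in $\operatorname{spt}\phi$. Therefore
$$\tilde F=(1-\Delta')^{-1}(\tilde F-\operatorname{div}'\tilde z)-(1-\Delta')^{-1}\operatorname{div}'\operatorname{div}'(\phi M).$$
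The last term tends to zero in distributions. It also tends to zero in measure, by the weak $(1,1)$ Calderón–Zygmund estimate. The first term on the right is precompact in $L^1_{\rm loc}$, because the Bessel kernel and its gradient are integrable. It tends to zero in distributions, and hence in $L^1_{\rm loc}$. We conclude that $F\to\Theta_k$ in measure on $D$.

*Counting transitions.* Fix a small $\delta$. By (4), (8) and Chebyshev's inequality, there are numbers $\omega_\varepsilon\to0$ with the following property. For all $y\in D$ outside a set of measure at most $C\sqrt\delta+o(1)$,
$$\int_{-1}^11_{\{u\notin K_\delta\}}e\,dt\le\sqrt\delta,\qquad\int_{-1}^1\big(e+\varepsilon^3|\partial_t^2u|^2\big)dt\le\delta^{-1/2},$$
$$|F(y)-\Theta_k|+\int_{-1}^1\big(|\xi|+\varepsilon|\nabla'u|^2\big)dt+\int_{\eta/4<|t|<1}e\,dt\le\omega_\varepsilon .$$
For such $y$ put $w(s)=u(y,\varepsilon s)$. Then $w'$ is bounded in $H^1$, hence in $C^{0,1/2}$, uniformly in $\varepsilon$ and $y$. Also $\int|\frac12w'^2-W(w)|\,ds\le\omega_\varepsilon$. For small $\varepsilon$ this has two consequences.

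* We have $w'\ne0$ wherever $|\varepsilon s|\le\eta/2$ and $w\in\overline{K_\delta}$. Otherwise $W(w)-\frac12w'^2\ge\delta^2/2$ on an interval of length independent of $\varepsilon$.
* We have $w\notin\overline{K_\delta}$ at $\varepsilon s=\pm\eta/2$. Otherwise a fixed amount of energy would lie in $\{|t|>\eta/4\}$.

So on each component of $\{|t|<\eta/2:u(y,t)\in K_\delta\}$, the function $u$ crosses a whole component of $K_\delta$ monotonically. Each crossing contributes
$$\sigma_\delta=\int_{K_\delta\cap[0,1]}\sqrt{2W}$$
to $\int|w'|\sqrt{2W(w)}\,ds$. Moreover,
$$0\le\tfrac12w'^2+W(w)-|w'|\sqrt{2W(w)}\le|\tfrac12w'^2-W(w)| .$$
If $N_y$ is the number of crossings below the level $k$, it follows that
$$|\Theta_k-N_y\sigma_\delta|\le\sqrt\delta+C\omega_\varepsilon .$$
The integers $N_y$ are bounded and $\sigma_\delta\to\sigma$. Letting $\varepsilon\to0$ and then $\delta\to0$ proves (i).

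If $k<\infty$ and $\Theta_k>0$, then $N_y\ge1$ for small $\delta$ and $\varepsilon$. So $u(y,\cdot)$ takes a value at most $k-1+C\delta$ in $\{|t|\le\eta/2\}$. Since $\delta$ is arbitrary, (ii) follows. ∎

**End of the proof of Theorem 1.** Consider $u_\varepsilon(x_0+rx)$, with parameter $\varepsilon/r$. This rescaling multiplies $\int e$ by $r^{1-n}$ and $\int v^2/\varepsilon$ by $r^{3-n}$.

At $\mu$-almost every $x_0$, the rescalings of $\mu$ converge, after a rotation, to $\Theta\pi$, where $\Theta$ is the density of $\mu$ at $x_0$. Also $\alpha(B_r(x_0))=O(r^{n-1})$ at $\mu$-almost every $x_0$. A diagonal sequence therefore satisfies the hypotheses of Lemma 7 with $k=\infty$. Hence $\Theta/\sigma$ is an integer. ∎

## 5. Spontaneous curvature: proof of Theorem 2

By (4), the energy in $\{u\notin I\}$ tends to zero locally. The primitives of $1_I\sqrt{2W}$ and $1_Ib$ are Lipschitz. Composing them with $u$ and passing to the limit shows that $E$ has locally finite perimeter, that $\mu_E\le\mu$, and that
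$$b(u)\nabla u\,dx\rightharpoonup a\nu_E\mu_E,\qquad R\nabla u\,dx\rightharpoonup H\mu-a\nu_E\mu_E. \tag{9}$$
Outside $\partial^*E$, inequality (2) now follows from (CS).

It remains to prove (2) on $\partial^*E$. The substitutions $u\mapsto1-u$, $W(s)\mapsto W(1-s)$ and $b(s)\mapsto-b(1-s)$ change the signs of $R$, $a$ and $h$. We may therefore assume $a\ge0$.

The idea is to press an auxiliary interface against $u$ from one side. We will show that on the contact set the diffuse curvature of $u$ is, on average, at most $h$.

### Step 0: blow-up

We may assume that $1_{\{u<k\}}e\,dx\rightharpoonup\mu_k$ for every $k\in\mathcal Z$. Choose $x_0\in\partial^*E$ to be a Lebesgue point, with respect to $\mathcal H\llcorner\partial^*E$, of the measures $\mu,\mu_k,\alpha,\beta,H\mu$. This includes the requirement that their singular parts have density zero there. Require also that $H(x_0)$ be normal. These conditions hold $\mathcal H$-almost everywhere on $\partial^*E$.

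Rotate so that $\nu_E(x_0)=\mathbf e_n$, and write $h=h(x_0)$. Let $\Theta,\Theta_k,\beta_0$ be the densities of $\mu,\mu_k,\beta$ at $x_0$. We must prove
$$\beta_0-\Theta h^2+2\sigma ah\ge\sigma a^2 . \tag{10}$$

From now on $u$ denotes $u_\varepsilon(x_0+rx)$, and $\varepsilon$ denotes the rescaled parameter. The rescaled residual is $R=v-rb(u)$. We first let $\varepsilon\to0$, and then let $r\to0$ along a sequence. **In this section $o(1)$ refers to this iterated limit.**

For fixed $r$, let $\mu^r,\alpha^r,H^r$ be the limits given by Theorem 1. As $r\to0$, we have $\mu^r\rightharpoonup\Theta\pi$, the rescaled sets converge to $\{t>0\}$, and
$$\alpha^r(B_3)\le Cr^2,\qquad\int_{B_3}|H^r-rh\mathbf e_n|\,d\mu^r=r\,o(1). \tag{11}$$

Let $Q=D\times(-\frac12,2)$. Fix $\varphi\in C_c^\infty(Q)$ with $\varphi\ge0$ and $\int\varphi\,d\pi=1$. Applying (8) to diagonal sequences gives $\int\varphi\,\varepsilon(\partial_nu)^2=\Theta+o(1)$. By (9), $r^{-1}\int\varphi R\,\partial_nu=\Theta h-\sigma a+o(1)$. Hence the function $\tilde R=R/r-h\varepsilon\partial_nu$ satisfies
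$$\int\varphi\,\frac{\tilde R^2}\varepsilon=\beta_0-\Theta h^2+2\sigma ah+o(1). \tag{12}$$

Let $\ell$ be the largest $k\in\mathcal Z$ with $k\le0$ and $\Theta_k=0$. In case (D), $\ell=0$ by (4). In case (P), suppose $k\le0$ and $\Theta_k>0$. By Lemma 7(ii), applied to a diagonal sequence, $u$ runs from below $k$ to near $1$ on most vertical lines. This forces $\Theta\ge|k|\sigma$, so $\ell$ exists.

For every $\eta\in(0,\frac12)$ we have
$$\int_{Q\cap\{u<\ell\}}e=o(1),\qquad\big|\{y\in D:\min_{|t|\le\eta}u(y,t)>\ell+\eta\}\big|=o(1). \tag{13}$$
The first statement holds because $\Theta_\ell=0$. If $\ell=0$, the second follows from the $L^1$ convergence of $u$. If $\ell<0$, it follows from Lemma 7(ii) with $k=\ell+1$, since a failure would persist along a diagonal sequence.

Put
$$L=1-\ell\ge1,\qquad\Phi(s)=\int_{-\infty}^s1_{(\ell,1)}\sqrt{2W}.$$
Then $\Phi\in C^{1,1}$ and $0\le\Phi\le L\sigma$.

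### Step 1: the obstacle problem

Let $U$ minimize
$$\mathcal I(U)=\int_Q e(U)-\Phi(U)\qquad\text{over }\{U\in H^1(Q):U\le u\}.$$
Truncation from below at an integer smaller than both $\ell$ and $\min_{\overline Q}u$ does not increase $\mathcal I$. So a bounded minimizer exists.

It solves an obstacle problem for the Laplacian with smooth obstacle and bounded right side. Therefore $U\in W^{2,q}_{\rm loc}(Q)$ for all $q<\infty$ [KS, Chapter IV]. Let $A=\{U=u\}$ and $N=\{U<u\}$. Almost everywhere,
$$\nabla U=\nabla u\ \text{ and }\ v(U)=v\quad\text{on }A,\qquad v(U)=\Phi'(U)\quad\text{on }N. \tag{14}$$

For an upper bound on $\mathcal I(U)$, let $q_\varepsilon(t)$ be a standard one-dimensional transition, equal to $\ell$ for $t\le\eta$ and to $1$ for $t\ge2\eta$, whose energy tends to $L\sigma$. Use $\min(u,q_\varepsilon)$ as a competitor. The set $\{u<q_\varepsilon\}$ lies in $\{u<\ell\}\cup\{t>\eta\}$, where $u$ has energy $o(1)$. On $\{t>2\eta\}$ the competitor tends to $1$ in $L^1$. Since $\eta$ is arbitrary,
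$$\mathcal I(U)\le L\sigma|D|-2L\sigma|D|+o(1)=-L\sigma|D|+o(1). \tag{15}$$

For a lower bound, put $X_\pm=\int_{Q\cap\{\pm t>0\}}\Phi(U)$. By (13) and $U\le u$, for all $y$ outside a set of measure $o(1)$ we have $\Phi(U(y,t))\le C\eta$ at some $|t|\le\eta$. Since $e(U)\ge|\nabla\Phi(U)|$, these lines satisfy
$$\int e(U)\,dt\ge\sup_{t>\eta}\Phi(U)+\sup_{t<-\eta}\Phi(U)-C\eta\ge\frac12\int_0^2\Phi(U)\,dt+2\int_{-1/2}^0\Phi(U)\,dt-C'\eta .$$
Consequently $\mathcal I(U)\ge-\frac12X_++X_--o(1)$. Since $X_+\le2L\sigma|D|$, comparison with (15) gives
$$\|\Phi(U)-L\sigma1_{\{t>0\}}\|_{L^1(Q)}=o(1),\qquad\int_Qe(U)\le L\sigma|D|+o(1). \tag{16}$$

By (16), $\partial_n\Phi(U)$ converges weakly to $L\sigma\pi$, and this limit accounts for all the energy of $U$. So the nonnegative function
$$e(U)-\partial_n\Phi(U)=\frac\varepsilon2|\nabla'U|^2+\frac{(\varepsilon\partial_nU-\Phi'(U))^2}{2\varepsilon}+\frac{W(U)}\varepsilon1_{\{U\notin(\ell,1)\}} \tag{17}$$
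is $o(1)$ in $L^1_{\rm loc}(Q)$. In particular, $e(U)$, $\varepsilon(\partial_nU)^2$ and $\partial_n\Phi(U)$ differ by $o(1)$ in $L^1_{\rm loc}(Q)$.

### Step 2: the energy of $U$ concentrates on the contact set

Test (5), written for $U$, with $\varphi\mathbf e_n$. By (17),
$$\int\varphi\,v(U)\partial_nU=-\int\big(e(U)-\varepsilon(\partial_nU)^2\big)\partial_n\varphi+\int\varepsilon\,\partial_nU\,\nabla'U\cdot\nabla'\varphi=o(1).$$
The contribution of $A$ to the left side is $o(1)$, by (11), (14) and Cauchy–Schwarz. On $N$ we have $v(U)\partial_nU=\partial_n\Phi(U)$. Hence
$$\int_N\varphi\,e(U)=o(1). \tag{18}$$
It follows that
$$\int_A\varphi\,\varepsilon(\partial_nu)^2=L\sigma+o(1),\qquad\int_A\varphi\,b(u)\partial_nu=aL\sigma+o(1). \tag{19}$$
For the second identity, use $|b|\le C\sqrt W$, (17) and (18) to replace the integral by $\int_Q\varphi\,\partial_n\Psi(U)$, where $\Psi(s)=\int_{-\infty}^s1_{(\ell,1)}b$. The function $\Psi$ is a continuous function of $\Phi$. So (16) gives $\Psi(U)\to aL\sigma1_{\{t>0\}}$ in $L^1(Q)$.

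### Step 3: the curvature on the contact set

We claim that
$$\frac1r\int_A\varphi\,v\,\partial_nu\le hL\sigma+o(1). \tag{20}$$

Fix $r$ and let $\varepsilon\to0$ along a subsequence. By (14), $v(U)^2/\varepsilon\le v^2/\varepsilon+2e(U)$. Thus Theorem 1 applies to $U$. It gives a limit measure $\bar\mu$, with $\bar\mu/\sigma$ integral, and a mean curvature $\bar H$.

We may assume that $\Phi(U)\to w$ in $L^1$, where $w\in BV(Q;\{0,\sigma,\dots,L\sigma\})$. We may also assume the weak convergences
$$1_Ae(U)\rightharpoonup\mu_A,\quad 1_Av\,\partial_nu\rightharpoonup f,\quad 1_A\nabla\Phi(U)\rightharpoonup\rho_A\bar\mu,\quad 1_N\nabla\Phi(U)\rightharpoonup\rho_N\bar\mu .$$
Then $\mu_A\le\bar\mu$, $\mu_A\le\mu^r$ and $|\rho_A|+|\rho_N|\le1$. Also $Dw=\rho\bar\mu$, where $\rho=\rho_A+\rho_N$. By (14),
$$(\bar H\cdot\mathbf e_n)\,\bar\mu=f+(\rho_N\cdot\mathbf e_n)\,\bar\mu . \tag{21}$$

Let $G$ be the set where $\rho\cdot\mathbf e_n>L/(L+1)$ and $\mu^r$ has positive $(n-1)$-density. The measure $\mu_A$ vanishes where the second condition fails. So (17) and (18) give
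$$\int_{Q\setminus G}\varphi\,d\bar\mu\le(L+1)\int\varphi\,(1-\rho\cdot\mathbf e_n)\,d\bar\mu+\int\varphi\,d(\bar\mu-\mu_A)=o(1). \tag{22}$$

By integrality, $|\rho|$ is $\bar\mu$-almost everywhere a ratio $i/j$ of integers with $0\le i\le L$ and $i\le j$. Any such ratio exceeding $L/(L+1)$ equals $1$. Thus $|\rho|=1$ on $G$. This has two consequences on $G$.

* We have $\bar\mu=|Dw|\le L\mu^r$.
* Equality holds in $|\rho|\le|\rho_A|+|\rho_N|$. So $\rho_N$ is a nonnegative multiple of $\rho$, and $\rho_N\cdot\mathbf e_n\ge0$.

By locality, $\bar H=H^r$ at $\bar\mu$-almost every point of $G$. Combining (21), (11) and (22), we find
$$\int_G\varphi\,df\le\int_G\varphi\,H^r\cdot\mathbf e_n\,d\bar\mu=r\big(hL\sigma+o(1)\big).$$
On the complement, (CS), (11) and (22) give
$$\int_{Q\setminus G}\varphi\,d|f|\le C\alpha^r(Q)^{1/2}\Big(\int_{Q\setminus G}\varphi\,d\mu_A\Big)^{1/2}=r\,o(1).$$
This proves (20), along the chosen subsequences.

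### Step 4: conclusion

Recall that $\tilde R=v/r-b(u)-h\varepsilon\partial_nu$. By (19) and (20),
$$\int_A\varphi\,\tilde R\,\partial_nu\le-aL\sigma+o(1).$$
Since $a\ge0$, Cauchy–Schwarz together with (12) and (19) gives
$$(aL\sigma)^2\le(\beta_0-\Theta h^2+2\sigma ah)\,L\sigma .$$
As $L\ge1$, this proves (10), and with it Theorem 2. ∎

## 6. Proof of Theorem 3

**Lower bounds.** Pass to a subsequence realizing the liminf, which we may assume is not $+\infty$. In (a), the signs of $\eta_1,\eta_2$ give bounds on $\int e$ and $\int R^2/\varepsilon$. In (b), $\int e$ is bounded by hypothesis, and (1) then bounds $\int R^2/\varepsilon$. Since $v^2/\varepsilon\le2R^2/\varepsilon+Ce$, Theorems 1 and 2 apply along a further subsequence.

On the torus, $\int\xi\to0$ and $\int e\to\mu(\Omega)$. So (1) and (2) give the inequality in (b).

In (a), the integrand of (1) is nonnegative and converges weakly to $\frac12(\beta+\gamma\mu)$. This measure is at least $\frac12((h-a)^2+\gamma)\mu_E$. By locality, $h$ is the classical mean curvature of $\partial E$.

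**Recovery of a single interface.** We use the construction of [BP], with a first-order corrector as in [PW]. Let $q$ solve $q'=\sqrt{2W(q)}$ with $q(0)=\frac12$. It converges exponentially to $0$ and $1$, and $\int q'^2=\sigma$.

The operator $\mathcal L=-\partial_z^2+W''(q)$ is self-adjoint on $L^2(\mathbb R)$, with core $C_c^\infty$ and kernel spanned by $q'$. By the definition of $a$, the function $b(q)-aq'$ is orthogonal to $q'$. So for every $\delta>0$ there is $q_1\in C_c^\infty(\mathbb R)$ such that
$$g=\mathcal Lq_1-b(q)+aq'\quad\text{satisfies}\quad\|g\|_{L^2}\le\delta .$$

Let $d$ be the signed distance to $\partial E$, positive in $E$. It is $C^2$ in a tubular neighbourhood, and $-\Delta d=h$ on $\partial E$. Put $u_\varepsilon=(q+\varepsilon q_1)(d/\varepsilon)$ near $\partial E$, and join this to $\chi_E$ with a fixed cutoff. The cutoff causes exponentially small errors. With $z=d/\varepsilon$,
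$$R=(-\Delta d-a)\,q'(z)+g(z)+O(\varepsilon)1_{\operatorname{spt}q_1}(z).$$
We have $u_\varepsilon\to\chi_E$ in $L^1$. By the coarea formula, $e\,dx\rightharpoonup\mu_E$, $\int|\xi|\to0$, and
$$\varepsilon^{-1}R^2dx\rightharpoonup\|(h-a)q'+g\|_{L^2(\mathbb R)}^2\ \mathcal H\llcorner\partial E .$$
In (a), these limit measures do not charge $\partial\Omega$. Letting $\delta\to0$ along a diagonal sequence gives the required recovery sequence, both in (a) and in the first case of (b).

**Recovery of a bilayer.** Let $a>0$ and $W_\varepsilon(s)=W(s)-\varepsilon\int_0^sb$. Fix a small $\delta_1>0$. For small $\varepsilon$:

* $W_\varepsilon\ge cs^2$ on $[0,1-\delta_1]$;
* $W_\varepsilon$ is convex on $[1-\delta_1,1]$;
* $W_\varepsilon(1)=-\varepsilon\sigma a<0$.

So $W_\varepsilon$ has a first positive zero $s_\varepsilon$. Here $1-s_\varepsilon$ is comparable to $\sqrt\varepsilon$, and $W_\varepsilon'(s_\varepsilon)\le-c\sqrt\varepsilon$.

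Let $\phi_\varepsilon$ be the even solution of $\phi''=W_\varepsilon'(\phi)$ with $\phi(0)=s_\varepsilon$. It is homoclinic to $0$. By convexity, $W_\varepsilon(s)\ge c\sqrt\varepsilon\,(s_\varepsilon-s)$ on $[1-\delta_1,s_\varepsilon]$. Hence $\phi_\varepsilon$ exceeds $1-\delta_1$ only on an interval of length $O(\varepsilon^{-1/4})$. Outside that interval it decays exponentially, uniformly in $\varepsilon$. Consequently
$$\int\phi_\varepsilon'^2=2\int_0^{s_\varepsilon}\sqrt{2W_\varepsilon}\to2\sigma,\qquad\int\big|\tfrac12\phi_\varepsilon'^2-W(\phi_\varepsilon)\big|=O(\varepsilon^{3/4}).$$

Let $d$ be a local signed distance to $\Gamma$. Put $u_\varepsilon=\phi_\varepsilon(d/\varepsilon)$, cut off at a fixed distance from $\Gamma$. Up to exponentially small errors, $R=-\phi_\varepsilon'(d/\varepsilon)\,\Delta d$. Therefore $u_\varepsilon\to0$ in $L^1$, $e\,dx\rightharpoonup2\sigma\mathcal H\llcorner\Gamma$, and
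$$\mathcal F_\varepsilon(u_\varepsilon)\to\sigma\int_\Gamma(|H|^2+\gamma)\,d\mathcal H .$$
This is the bound in (b). ∎
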